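\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Car}{\mathrm{Car}}

\begin{document}

\title{\bf A $T1$ theorem with paraproducts for Zygmund dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fefferman and Pipher proved weighted estimates for multipliers associated with the Zygmund dilations of $\R^3$. Hyt\"onen, Li, Martikainen and Vuorinen extended these estimates to non-convolution operators that are paraproduct free. We prove a $T1$ theorem in this setting with no such cancellation hypothesis. A singular integral of Journ\'e's class whose kernel has Zygmund decay is bounded, together with its partial adjoints, on $L^p(w)$ for all Zygmund $A_p$ weights $w$ if and only if it is weakly bounded and it and its partial adjoints map $1$ into product $BMO$. The proof uses a new packing theorem: the rectangles of a given eccentricity on which a Zygmund weight violates the $A_2$ condition form a Carleson family.
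\end{abstract}

\tableofcontents

\section{Introduction}

The $T1$ theorem of David and Journ\'e [DJ] reduces the $L^2$ boundedness of a singular integral to weak boundedness and the conditions $T1,T^*1\in BMO$. Journ\'e [J] found its analogue for product dilations, where the partial adjoints of $T$ must be tested as well. Dyadic versions are due to Martikainen [M] and Ou [O], and a version on products of Carnot--Carath\'eodory spaces is due to Han, Li and Lin [HLL].

Between the one-parameter and the product dilations of $\R^3$ lie the Zygmund dilations
$$(x_1,x_2,x_3)\mapsto(\delta_1x_1,\delta_2x_2,\delta_1\delta_2x_3).$$
Their natural weights satisfy the $A_p$ condition only on rectangles with $|I_3|=|I_1||I_2|$. This class, denoted by $A_{p,Z}$, is larger than the product $A_p$ class, and its members need not be $A_p$ weights in $x_3$. Estimates with these weights therefore do not follow from the product theory. R.~Fefferman [F] proved them for the maximal function. Convolution operators were studied by Ricci and Stein [RS] and by Han, Li, Lin and Tan [HLLT], and Fefferman and Pipher [FP] obtained the weighted estimates for multipliers.

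The non-convolution theory was begun by Hyt\"onen, Li, Martikainen and Vuorinen [HLMV]. With $\tau_i=|x_i-y_i|$, their kernels have size
\begin{equation}\label{size}
\frac1{\tau_1\tau_2\tau_3}\Big(\frac{\tau_1\tau_2}{\tau_3}+\frac{\tau_3}{\tau_1\tau_2}\Big)^{-\theta}.
\end{equation}
They proved $A_{p,Z}$ estimates for $\theta=1$ and showed that these can fail for a fixed $\theta<1$. Their operators are assumed to be paraproduct free, which means that the full and partial $T1$ expressions vanish. Foster, Li and Martikainen [FLM] recently obtained a complete $T1$ theorem in the flag setting. They describe it as the first beyond the pure product setting, and they name the full $T1$ theorem for Zygmund dilations as a further goal.

The purpose of this paper is to prove such a theorem, Theorem A below. We consider singular integrals of Journ\'e's class whose kernels satisfy one half of the decay \eqref{size}, with matching smoothness in the first two variables. We show that the $T1$ conditions are necessary and sufficient for all $A_{p,Z}$ estimates for $T$ and its partial adjoints. In particular, the unweighted $L^2$ bounds imply the weighted ones. The equivalence of the $T1$ conditions with the unweighted bounds is Journ\'e's theorem. The passage to Zygmund weights is what is new.

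We start from the main idea of [HLL]. There, no operator with a prescribed value of $T1$ is constructed. The bilinear form is expanded first, and in each variable a constant is subtracted from the coarser function. Every resulting term is estimated by almost orthogonality in some variables and by a Carleson measure estimate in the others. We use this idea in dyadic form, where the expansion is that of [BCR]; see also [GH] and [AMV]. Its advantage for us is that the pieces need not be singular integrals. We may therefore cut them along families of rectangles that depend on $T$ or on the weight.

Two difficulties have to be overcome. Say that a rectangle has level $n$ if $|I_3|=2^n|I_1||I_2|$. A Zygmund weight may cost a factor $2^{\eta n}$, with $\eta<1$, on rectangles of level $n>0$, so we need coefficients that decay in $n$. The first difficulty is that the paraproduct coefficients in $x_3$ do not decay, because $T$ may act in that variable like multiplication by a bounded function. We split off this multiplication at a stopping time. What remains decays, and what is split off still satisfies a Carleson condition.

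The second difficulty is that the decay of individual coefficients gives no decay of their Carleson norm. Even when $I_3$ is fixed, infinitely many shapes $I_1\times I_2$ have level $n$. We deal with this by a property of the weight, Theorem C. If the $A_2$ condition fails on a rectangle of level $n$, the weight must oscillate both in $x_1$ and in $x_2$ near the scales of that rectangle. It follows that these exceptional rectangles form a Carleson family with constant $O(n^4)$. On them the decay of individual coefficients is enough. On all other rectangles the weight costs nothing, and the Carleson norms are enough.

Section 2 contains the notation and three preliminary lemmas. In Section 3 we state the $T1$ theorem, prove the necessity of its conditions, and then prove their sufficiency. The packing theorem is proved in Section 4, independently of Section 3. Section 5 comments on the hypotheses.

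\section{Notation and preliminaries}

\subsection{Rectangles and Zygmund weights}

Dyadic intervals are the intervals $2^{-p}[j,j+1)$ with $p,j\in\Z$. For such an interval $I$, let $I^{(l)}$ be its $l$th ancestor and let $I\dotplus m=I+m|I|$. We write $\av m=1+|m|$ for integers $m$, and $\av f_E$ for the average of $f$ over $E$. If $I_\pm$ are the halves of $I$, set
$$h_I^0=1_I,\qquad h_I^1=h_I=1_{I_-}-1_{I_+},\qquad d_If=\av{fh_I}_I .$$
For rectangles $I=I_1\times\dots\times I_d$ these operations are applied coordinatewise, and $I_S=\prod_{i\in S}I_i$. The concentric dilate of $I$ is denoted by $cI$. An average in some of the variables is regarded as a function of the others. The span of the indicators of dyadic rectangles in $\R^d$ is $\cS_d$. The strong maximal operator is $M$, and $M_rf=(M|f|^r)^{1/r}$.

The \emph{level} of a rectangle $I\subset\R^3$ is
$$n(I)=\log_2\frac{|I_3|}{|I_1||I_2|}.$$
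Let $M_Z$ be the maximal operator over all rectangles of level $0$, dyadic or not. Let $A_{p,Z}$ be the class of weights that satisfy the $A_p$ condition on these rectangles.

\begin{theorem}[{[F]; see also [FP]}]\label{fef}
If $1<p<\infty$ and $w\in A_{p,Z}$, then $M_Z$ is bounded on $L^p(w)$, with a bound depending only on $p$ and the $A_{p,Z}$ constant of $w$.
\end{theorem}

Thus these rectangles form a Muckenhoupt basis, and extrapolation applies [CMP, Theorem 3.9]. That is, if a family of pairs $(F,f)$ satisfies $\|F\|_{L^2(w)}\lesssim\|f\|_{L^2(w)}$ for all $w\in A_{2,Z}$, with a bound depending on the $A_{2,Z}$ constant, then it satisfies the same inequality in $L^p(w)$ for all $1<p<\infty$ and $w\in A_{p,Z}$.

Let $M_-$ be the maximal operator over all rectangles of level at most $0$.

\begin{lemma}\label{weights}
Let $w\in A_{2,Z}$ and $\sigma=w^{-1}$. Then $w$ is an $A_2$ weight in $x_1$, and in $x_2$, uniformly for almost all values of the other variables. Moreover, there are $s_0>1$, $t>1$ and $A_0$, depending only on the $A_{2,Z}$ constant, such that
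\begin{itemize}
\item[(a)] $\av{w^s}_Q\av{\sigma^s}_Q\le A_0$ whenever $n(Q)\le0$ and $1\le s\le s_0$;
\item[(b)] $M_{-,t}f=(M_-|f|^t)^{1/t}$ is bounded on $L^2(w)$ and on $L^2(\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
These facts are standard, and we recall the argument. Let $w\in A_{p,Z}$. Fix $I_1$ and shrink $I_2\times I_3$ to a point, keeping the level equal to $0$. Lebesgue's theorem gives the $A_p$ condition in $x_1$, and the same works for $x_2$. If $M^{x_1}$ is the maximal operator in $x_1$, then $M_-\le2M^{x_1}M_Z$. So $M_-$ is bounded on $L^p(w)$, and the $A_p$ condition holds whenever $n(Q)\le0$.

Now let $p=2$ and $Q=R\times I_3$ with $n(Q)\le0$. The reverse H\"older inequality in $x_1$ and $x_2$ gives $\av{w^s}_R\lesssim\av w_R^s$ for almost every $x_3$, if $s$ is close to $1$. Since $\av w_R^{-1}\le\av\sigma_R$, the function $\av w_R$ satisfies the $A_2$ condition on all subintervals of $I_3$. The reverse H\"older inequality in $x_3$ then gives $\av{w^s}_Q\lesssim\av w_Q^s$. The same holds for $\sigma$, and (a) follows. By (a), $w$ and $\sigma$ belong to $A_{p,Z}$ with $p=1+1/s_0$. This gives (b) with $t=2/p$.
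\end{proof}

\subsection{Carleson sequences}

For a sequence indexed by the dyadic rectangles of $\R^d$, put
$$\|a\|_{\Car}^2=\sup_\Omega\frac1{|\Omega|}\sum_{Q\subset\Omega}|a_Q|^2|Q|,$$
where $\Omega$ ranges over sets of finite positive measure. When $d=0$, the space is one point of mass one and $\|a\|_\Car=|a|$. The next lemma is the duality of Chang and Fefferman [CF], with large subsets in place of rectangles as in [FJ].

\begin{lemma}\label{dual}
If $c_Q\ge0$, $E_Q\subset Q$ and $|E_Q|\ge|Q|/2$, then
$$\sum_Q|a_Q|c_Q|Q|\lesssim\|a\|_\Car\int\Big(\sum_Qc_Q^21_{E_Q}\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $H$ be the integrand, which we may assume integrable. Set $\Omega_j=\{H>2^j\}$ and $\widetilde\Omega_j=\{M1_{\Omega_j}>1/4\}$. If $c_Q>0$, put $Q$ in $\mathcal F_j$, where $j$ is the largest integer with $|Q\cap\Omega_j|>|Q|/4$. For $Q\in\mathcal F_j$ we have $Q\subset\widetilde\Omega_j$ and $|E_Q\setminus\Omega_{j+1}|\ge|Q|/4$. Hence
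$$\sum_{Q\in\mathcal F_j}c_Q^2|Q|\le4\int_{\widetilde\Omega_j\setminus\Omega_{j+1}}H^2\lesssim2^{2j}|\Omega_j|.$$
By the Cauchy--Schwarz inequality, $\mathcal F_j$ contributes at most $C\|a\|_\Car2^j|\Omega_j|$. Now sum over $j$.
\end{proof}

We also use the following consequence of the layer cake formula. If a family $\mathcal F$ satisfies $\sum_{Q\in\mathcal F,\,Q\subset\Omega}|Q|\le\Lambda|\Omega|$ for all $\Omega$, then
\begin{equation}\label{embed}
\sum_{Q\in\mathcal F}|Q|\inf_QH\le\Lambda\int H\qquad\text{for all }H\ge0.
\end{equation}

\subsection{A Littlewood--Paley estimate for arbitrary weights}

Fix $s>1$. For a positive function $\rho$ with $\rho^s$ locally integrable, write $[\rho]_E=\av{\rho^s}_E^{1/s}$. For a dyadic interval $L$ let
$$\Psi(L)=\{h_L,\ 1_{L\dotplus1}-1_L,\ 1_{L\dotplus(-1)}-1_L\}.$$
For $X\subset\{1,2,3\}$ and a dyadic rectangle $L\subset\R^3$, define
$$D_L^Xf=\sum\frac1{|L|}\Big|\int f\,\psi_1\otimes\psi_2\otimes\psi_3\Big|.$$
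The sum is over $\psi_i\in\Psi(L_i)$ for $i\in X$, and $\psi_i=1_{L_i}$ for $i\notin X$. Note that $D_L^Xf\lesssim\av{|f|}_{3L}$.

\begin{lemma}\label{bump}
With a constant depending only on $s$,
$$\sum_{L_X}|L_X|\int\sup_{L_{X^c}\ni x}\frac{(D_L^Xf)^2}{[\rho]_{3L}}\,dx\lesssim\int_{\R^3}\frac{|f|^2}\rho ,$$
where $x$ denotes the variables outside $X$.
\end{lemma}

The one-variable inequality \eqref{haar} below is known, even with smaller bumps; see [W] and [NRTV]. Mixed square and maximal functions of this type appear in [MPTT].

\begin{proof}
We may take $f$ real. We first show that, in one variable and for any dyadic lattice,
\begin{equation}\label{haar}
\sum_J|J|\frac{|d_Jf|^2}{[\rho]_J}\lesssim\int\frac{|f|^2}\rho .
\end{equation}
Let $a=1/s$ and $\Phi(x,v)=x^2v^{-a}$. With $z=x\zeta/v$, the second derivative of $\Phi$ in the direction $(\xi,\zeta)$ is
$$v^{-a}\big(2\xi^2-4a\xi z+a(a+1)z^2\big)\ge2\,\frac{1-a}{1+a}\,v^{-a}\xi^2 .$$
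Put $\Phi_J=\Phi(\av f_J,\av{\rho^s}_J)$. On the segment joining the points that correspond to $J_-$ and $J_+$ we have $v\le2\av{\rho^s}_J$. Therefore
$$|J_-|\Phi_{J_-}+|J_+|\Phi_{J_+}-|J|\Phi_J\gtrsim|J|\,|d_Jf|^2/[\rho]_J.$$
The left side telescopes, and $0\le|J|\Phi_J\le\int_Jf^2/\rho$ by Jensen's inequality. This proves \eqref{haar}.

Next let $\psi_L\in\Psi(L)$. The intervals $3L$ split into three dyadic lattices [LN]. Expand $\psi_L=\sum_{J\subset3L}c_Jh_J$ in the lattice that contains $3L$. Then $|c_J|\le1$, and $c_J=0$ unless $J$ contains a jump of $\psi_L$. So for each $l\ge0$ at most three intervals with $|J|=2^{-l}|3L|$ contribute. They satisfy $[\rho]_J\le2^{l/s}[\rho]_{3L}$. Consequently
$$\frac{|\int f\psi_L|}{(|L|[\rho]_{3L})^{1/2}}\lesssim\sum_{l\ge0}2^{-l(1-1/s)/2}\sum_J\frac{|J|^{1/2}|d_Jf|}{[\rho]_J^{1/2}},$$
where the inner sum is over these intervals. For fixed $l$, an interval $J$ determines $L$. Minkowski's inequality and \eqref{haar} give
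$$\sum_L\frac{|\int f\psi_L|^2}{|L|[\rho]_{3L}}\lesssim\int\frac{|f|^2}\rho .$$

Apply this in each variable of $X$ in turn, replacing the weight by its $L^s$ average at each step. Let $\varphi_{L_X}$ be the function of $x$ obtained by pairing $f$ with $|L_X|^{-1}\bigotimes_{i\in X}\psi_i$, and let $U_{L_X}=[\rho]_{3L_X}$. We obtain
$$\sum_{L_X}|L_X|\int|\varphi_{L_X}|^2U_{L_X}^{-1}\,dx\lesssim\int|f|^2/\rho .$$
Finally, let $q=(2s)'<2$. H\"older's inequality shows that, on $L_{X^c}$,
$$\av{|\varphi_{L_X}|}_{L_{X^c}}\lesssim[\rho]_{3L}^{1/2}\,M_q\big(\varphi_{L_X}U_{L_X}^{-1/2}\big).$$
The lemma follows because $M_q$ is bounded on $L^2$.
\end{proof}

\section{$T1$ theorem for Zygmund dilations}

\subsection{Singular integrals with Zygmund decay}

We identify an operator with its bilinear form $T(f,g)=\int Tf\cdot g$ on $\cS_d\times\cS_d$. For $A\subset\{1,\dots,d\}$, the \emph{partial adjoint} $T^A$ is defined on tensor products by exchanging the $i$th factors of $f$ and $g$ for all $i\in A$. Thus $T$ and $T^*$ are among the $T^A$. For $F,G\in\cS_1$, let $T_i(F,G)$ be the form in $d-1$ variables obtained by placing $F$ and $G$ in the $i$th variable.

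Fix $0<\alpha\le1$. Journ\'e's class is defined by induction, starting from $CZ_0=\mathbb C$. We call $T$ a \emph{singular integral on $\R^d$} if for each $i$ there is a $CZ_{d-1}$-valued kernel $\cK_i(x,y)$, $x\ne y$, with the following properties. For disjoint dyadic intervals $I$ and $J$,
$$T_i(1_J,1_I)=\int_I\int_J\cK_i(x,y)\,dy\,dx.$$
In the norm of $CZ_{d-1}$ we have $\|\cK_i(x,y)\|\le C|x-y|^{-1}$ and, for $|u|\le|x-y|/2$,
$$\|\cK_i(x+u,y)-\cK_i(x,y)\|+\|\cK_i(x,y+u)-\cK_i(x,y)\|\le C|u|^\alpha|x-y|^{-1-\alpha}.$$
The Banach space $CZ_d$ consists of the singular integrals for which every $T^A$ is bounded on $L^2$. Its norm is the sum of these operator norms and the best constant $C$. A singular integral has the \emph{weak boundedness property} (WBP) if
$$\|T_i(1_I,1_I)\|_{CZ_{d-1}}\le C|I|\qquad\text{for all $i$ and all dyadic }I.$$

\begin{definition}
Let $0<\theta<1$. A form $T$ on $\R^3$ satisfies $(Z_\theta)$ if there are a measurable function $\cK$ and an exponent $\gamma\in(\theta,1]$ such that
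$$T(1_J,1_I)=\int_I\int_J\cK(x,y)\,dy\,dx$$
for all dyadic rectangles with $I_3\cap J_3=\emptyset$, and
\begin{equation}\label{Z}
\big|\Delta_1^{e_1}\Delta_2^{e_2}\cK(x,y)\big|\le
C\Big(\frac{|u_1|}{\tau_1}\Big)^{\gamma e_1}\Big(\frac{|u_2|}{\tau_2}\Big)^{\gamma e_2}
\frac1{\tau_1\tau_2\tau_3}\Big(\frac{\tau_1\tau_2}{\tau_3}\Big)^\theta
\end{equation}
for $e_1,e_2\in\{0,1\}$. Here $\tau_i=|x_i-y_i|$, and $\Delta_i$ is a difference in either $x_i$ or $y_i$ with increment $|u_i|\le\tau_i/2$. A \emph{Zygmund singular integral} is a singular integral on $\R^3$ that satisfies $(Z_\theta)$ for values of $\theta$ arbitrarily close to $1$.
\end{definition}

The integral above converges absolutely because $0<\theta<1$. The size \eqref{size} with exponent $1$ implies the size bound in \eqref{Z} for every $\theta<1$, even if a logarithmic factor is added.

For example, let $\cK=\sum_{j,k}\cK_{jk}$, where $\cK_{jk}$ is supported in $\tau_1\le2^j$, $\tau_2\le2^k$, $\tau_3\le2^{j+k}$, is bounded by $2^{-2(j+k)}$, and is smooth at these scales. On the support of $\cK_{jk}$ we have $2^{-2(j+k)}\le2^{(\theta-1)(j+k)}\tau_3^{-1-\theta}$. Summation gives \eqref{Z} with $\gamma=1$ for all $\theta<1$. No cancellation is required of the $\cK_{jk}$.

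If $T$ has the WBP, the series $T^A(1,h_I)=\sum_{m\in\Z^d}T^A(1_{I\dotplus m},h_I)$ converges absolutely; see \eqref{T1} below. We say that $T^A1\in BMO$ if the sequence $|I|^{-1}T^A(1,h_I)$ has finite Carleson norm. This is the dyadic product $BMO$ condition.

\begin{TheoremA}
For a Zygmund singular integral $T$, the following are equivalent.
\begin{itemize}
\item[(i)] Every $T^A$ is bounded on $L^2(\R^3)$.
\item[(ii)] $T$ has the WBP, and $T^A1\in BMO$ for every $A$.
\item[(iii)] Every $T^A$ is bounded on $L^p(w)$ for all $1<p<\infty$ and all $w\in A_{p,Z}$.
\end{itemize}
\end{TheoremA}

For an individual weight less decay is needed.

\begin{TheoremB}
For each $w\in A_{2,Z}$ there is $\theta_0<1$, depending only on the $A_{2,Z}$ constant of $w$, with the following property. If a singular integral $T$ on $\R^3$ satisfies {\rm(ii)} and $(Z_\theta)$ for some $\theta>\theta_0$, then
$$|T(f,g)|\le C\|f\|_{L^2(w)}\|g\|_{L^2(w^{-1})},\qquad f,g\in\cS_3.$$
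The constant depends on $w$ only through its $A_{2,Z}$ constant.
\end{TheoremB}

The hypotheses of Theorem B pass to partial adjoints. So Theorem B and extrapolation give (ii)$\Rightarrow$(iii). The implication (iii)$\Rightarrow$(i) is trivial. We prove (i)$\Rightarrow$(ii) in Subsection 3.2 and Theorem B in Subsection 3.3.

\subsection{Necessary conditions}

This part belongs to the product theory. We record it in the form needed later.

\begin{lemma}\label{freeze}
Every $T\in CZ_d$ has the WBP, with constant at most $C\|T\|_{CZ_d}$. If a singular integral has the WBP, then $\|T_i(1_{I\dotplus m},1_I)\|_{CZ_{d-1}}\lesssim|I|$ and
$$\|T_i(h^e_{I\dotplus m},h^{e'}_I)\|_{CZ_{d-1}}\lesssim|I|\av m^{-1-\alpha}\qquad\text{for }(e,e')\ne(0,0).$$
\end{lemma}

\begin{proof}
If $T\in CZ_d$, the partial adjoints of $T_i(1_I,1_I)$ have norms at most $|I|\|T\|_{CZ_d}$. Its kernels are $(\cK_j(x,y))_i(1_I,1_I)$ for $j\neq i$. So the first assertion follows by induction on $d$.

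For the second, when $|m|\le1$ we split both intervals into halves and use the WBP and the size of $\cK_i$. When $|m|\ge2$ we use the size of $\cK_i$ if $e=e'=0$. Otherwise we subtract the value of $\cK_i$ at the centre of an interval that carries a Haar function.
\end{proof}

Applying the lemma in each variable, we see that the WBP implies
\begin{equation}\label{T1}
|T(h^e_{I\dotplus m},h_I^{e'})|\lesssim|I|\prod_{i:\,(e_i,e_i')\ne(0,0)}\av{m_i}^{-1-\alpha}
\end{equation}
for all dyadic rectangles $I$, all $m\in\Z^d$ and all $e,e'\in\{0,1\}^d$.

We now use two known results. First, if $U\in CZ_d$, then $\|Uf\|_{BMO}\lesssim\|U\|_{CZ_d}\|f\|_\infty$ for $f\in L^2\cap L^\infty$, where $BMO$ is the Chang--Fefferman space [J]. Second, every $b$ in this space satisfies $\|(\av{bh_Q}_Q)_Q\|_\Car\lesssim\|b\|_{BMO}$; see [Tr]. Take $f=1_{[-2^j,2^j)^d}$ and let $j\to\infty$. By \eqref{T1} and Fatou's lemma,
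\begin{equation}\label{journe}
\big\|\big(|Q|^{-1}U(1,h_Q)\big)_Q\big\|_\Car\lesssim\|U\|_{CZ_d}.
\end{equation}
Together with Lemma \ref{freeze}, this proves (i)$\Rightarrow$(ii).

Condition (ii) also contains the partial $T1$ conditions. Let $\{1,2,3\}=S\cup P$ be a partition, and fix $A$, $I_S$, $m\in\Z^S$ and $e\in\{0,1\}^S$. Then (ii) implies
\begin{equation}\label{T2}
\Big\|\Big(|I|^{-1}T^A\big(h^e_{I_S\dotplus m}\otimes1,\ h_I\big)\Big)_{I_P}\Big\|_\Car\lesssim\prod_{i\in S}\av{m_i}^{-1-\alpha}.
\end{equation}
For $S=\emptyset$ this is the hypothesis. For $S\ne\emptyset$, apply Lemma \ref{freeze} in the variables of $S$, and then \eqref{journe} to the resulting element of $CZ_{|P|}$.

\subsection{Sufficient conditions}

We prove Theorem B. The only properties of $T$ that we use are \eqref{T1}, \eqref{T2} and $(Z_\theta)$. Throughout, $\sigma=w^{-1}$, and $s_0,t,A_0$ are as in Lemma \ref{weights}.

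\subsubsection{Decomposition of the bilinear form}

Let $B$ be a form in one variable that satisfies \eqref{T1}, and let $F,G\in\cS_1$. Let $E_p$ be the averaging operator over dyadic intervals of length $2^{-p}$. Then $B(E_pF,E_pG)$ equals $B(F,G)$ for large $p$, and it is $O(2^p)$ as $p\to-\infty$. Telescope in $p$. In each term that contains $E_pF$ or $E_pG$, add and subtract its value on the interval that carries the Haar function. This gives the absolutely convergent expansion
\begin{equation}\label{one}
B(F,G)=\sum_\lambda\sum_Ib_\lambda(I)\,|I|\,u_{\lambda,I}(F)\,v_{\lambda,I}(G),
\end{equation}
where the \emph{labels} $\lambda$ are as follows.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l|l}
\lambda&b_\lambda(I)|I|&u_{\lambda,I}(F)&v_{\lambda,I}(G)\\ \hline
(1,m),\ m\in\Z&B(h_{I\dotplus m},h_I)&d_{I\dotplus m}F&d_IG\\
(2,m),\ m\ne0&B(1_{I\dotplus m},h_I)&\av F_{I\dotplus m}-\av F_I&d_IG\\
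(3,m),\ m\ne0&B(h_I,1_{I\dotplus m})&d_IF&\av G_{I\dotplus m}-\av G_I\\
\pi&B(1,h_I)&\av F_I&d_IG\\
\pi^*&B(h_I,1)&d_IF&\av G_I
\end{array}$$
In the third variable we shall need one more label, $\mu$, with $u_{\mu,I}(F)=\av F_I$ and $v_{\mu,I}(G)=\av G_I$. Its coefficient is zero for now.

By \eqref{T1} we may apply \eqref{one} in all three variables, first to tensor products and then, by linearity, to all $f,g\in\cS_3$. We get
\begin{equation}\label{three}
T(f,g)=\sum_{\lambda=(\lambda_1,\lambda_2,\lambda_3)}\ \sum_Ia_\lambda(I)\,|I|\,u_{\lambda,I}(f)\,v_{\lambda,I}(g),
\end{equation}
where $u_{\lambda,I}$ and $v_{\lambda,I}$ are tensor products of the functionals in the table. Let $S=S(\lambda)$ be the set of $i$ for which $\lambda_i$ has the form $(j,m_i)$, and let $P$ be its complement. We put $m_i=0$ for $i\in P$.

\begin{definition}
An array $a_\lambda(I)$ is \emph{admissible} if the following hold.
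\begin{itemize}
\item[(a)] For some $\varepsilon>0$, and for all $\lambda$ and $I_S$,
$$\|(a_\lambda(I))_{I_P}\|_\Car\lesssim c_\lambda:=\prod_{i\in S}\av{m_i}^{-1-\varepsilon}.$$
\item[(b)] If $\lambda_3=\mu$, then for fixed $\lambda$, $I_1$ and $I_2$ the intervals $I_3$ with $a_\lambda(I)\ne0$ are disjoint.
\end{itemize}
We write $\Sigma(a;f,g)$ for the sum of the absolute values of the terms on the right of \eqref{three}.
\end{definition}

The array in \eqref{three} is admissible with $\varepsilon=\alpha$. This is \eqref{T2}, with $A$ the set of variables whose label is $(3,m)$ or $\pi^*$.

We split the terms of $\Sigma(a;f,g)$ once more. For $i\in S$ let $\nu_i$ be the least integer with $\av{m_i}\le2^{\nu_i}$, and put $|\nu|=\sum_{i\in S}\nu_i$. In one variable,
$$\av F_{I\dotplus m}-\av F_I=\sum_{l=1}^\nu\big(\pm d_{(I\dotplus m)^{(l)}}F\pm d_{I^{(l)}}F\big)+\big(\av F_{(I\dotplus m)^{(\nu)}}-\av F_{I^{(\nu)}}\big),$$
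and the last two intervals are equal or adjacent. Let
$$X=S\cup\{i:\lambda_i=\pi^*\},\qquad Y=S\cup\{i:\lambda_i=\pi\}.$$
It follows that each term of $\Sigma(a;f,g)$ is bounded by a sum of at most $C\prod(1+\nu_i)$ \emph{elementary terms}
\begin{equation}\label{elem}
|a_\lambda(I)|\,|I|\,D_L^Xf\,D_{L'}^Yg .
\end{equation}
To each elementary term we attach a third rectangle $K$. For $i\in P$ we have $L_i=L_i'=K_i=I_i$. For $i\in S$, the triple $(L_i,L_i',K_i)$ is
\begin{equation}\label{alt}
\big((I_i\dotplus m_i)^{(l)},\ I_i,\ I_i^{(\nu_i)}\big)\qquad\text{or}\qquad\big(I_i^{(l)},\ I_i,\ I_i^{(l)}\big),\qquad0\le l\le\nu_i,
\end{equation}
with $L_i$ and $L_i'$ exchanged when $\lambda_i=(3,m_i)$. In all cases $L,L'\subset3K$, and no side of $L$ or $L'$ is longer than the corresponding side of $K$.

A \emph{class} of elementary terms is obtained by fixing $\nu$ and, in each variable, the type of the label, the alternative in \eqref{alt} and the value of $l$. There are at most $C\prod(1+\nu_i)$ classes for each $\nu$. So it suffices to estimate each class with a factor $2^{-\varepsilon|\nu|}$. Within a class, every $\Phi\ge0$ satisfies
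\begin{equation}\label{count}
\sum_{I_S,m}c_\lambda|I_S|\,\Phi(L_S,L_S',K_S)\lesssim2^{-\varepsilon|\nu|}\sum_{K_S}\ \sum_{L_S,L'_S\subset3K_S}\frac{|L_S||L_S'|}{|K_S|}\,\Phi(L_S,L_S',K_S).
\end{equation}
On the right, $L_S$ and $L_S'$ have the sizes relative to $K_S$ that the class prescribes. To check \eqref{count}, note that $c_\lambda\lesssim2^{-(1+\varepsilon)|\nu|}$. A triple of the first kind in \eqref{alt} comes from at most $2^l$ values of $m_i$, and one of the second kind from at most $2^{\nu_i+1}$. In both cases this number, multiplied by $2^{-\nu_i}|I_i|$, is at most $2|L_i||L_i'|/|K_i|$.

\subsubsection{Almost orthogonality and Carleson estimates on regular rectangles}

Fix $s\in(1,s_0]$. A dyadic rectangle $Q\subset\R^3$ is \emph{regular} if
$$\av{w^s}_{5Q}\av{\sigma^s}_{5Q}\le250^2A_0,$$
and \emph{exceptional} otherwise. An elementary term is regular if $L$, $L'$ and $K$ are all regular.

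\begin{prop}\label{regular}
For an admissible array, the sum of the regular elementary terms is at most $C\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)}$. In particular, taking $w=1$, we have
\begin{equation}\label{unw}
\Sigma(a;f,g)\lesssim\|f\|_2\|g\|_2 .
\end{equation}
\end{prop}

\begin{proof}
Fix a class. Let $x$ denote the variables in $P$, and define the following functions of $x$:
$$\sigma_L=[\sigma]_{3L_S},\qquad\sigma_K=[\sigma]_{5K_S},\qquad w_{L'}=[w]_{3L'_S},\qquad w_K=[w]_{5K_S}.$$
For a regular term, we claim that there is a set $E\subset I_P$ with $|E|\ge|I_P|/2$ on which
\begin{equation}\label{major}
[\sigma]_{3L}\,[w]_{3L'}\lesssim\frac{\sigma_L(x)}{\sigma_K(x)}\,\frac{w_{L'}(x)}{w_K(x)}.
\end{equation}
Indeed, by Chebyshev's inequality each of the four bounds
$$[w]_{3L_S}(x)\lesssim[w]_{5L},\quad[\sigma]_{3L'_S}(x)\lesssim[\sigma]_{5L'},\quad\sigma_K(x)\lesssim[\sigma]_{5K},\quad w_K(x)\lesssim[w]_{5K}$$
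fails on at most one eighth of $I_P$, if the constants are large. Let $E$ be the set where all four hold. Since $\sigma_L\cdot[w]_{3L_S}\ge1$ and $L$ is regular, on $E$ we have $\sigma_L\gtrsim[w]_{5L}^{-1}\gtrsim[\sigma]_{3L}$. Likewise $w_{L'}\gtrsim[w]_{3L'}$. Since $K$ is regular, $\sigma_Kw_K\lesssim1$ on $E$. This proves \eqref{major}.

Put
$$\mathbf F_{L_S}(x)^2=\sum_{L_{X\cap P}}\sup_{L_{X^c}}\frac{(D^X_Lf)^2}{[\sigma]_{3L}}1_{L_P}(x),\qquad
\mathbf G_{L'_S}(x)^2=\sum_{L'_{Y\cap P}}\sup_{L'_{Y^c}}\frac{(D^Y_{L'}g)^2}{[w]_{3L'}}1_{L'_P}(x).$$
By Lemma \ref{bump},
\begin{equation}\label{FG}
\sum_{L_S}|L_S|\,\|\mathbf F_{L_S}\|_2^2\lesssim\|f\|_{L^2(w)}^2,\qquad\sum_{L'_S}|L'_S|\,\|\mathbf G_{L'_S}\|_2^2\lesssim\|g\|_{L^2(\sigma)}^2 .
\end{equation}
Fix $I_S$ and $m$. Apply Lemma \ref{dual}, with the sets $E$, to the sum over those $I_P$ for which the term is regular and $a_\lambda(I)\ne0$. Each variable of $P$ belongs to $X$ or to $Y$, unless it has the label $\mu$. In that case, by (b), at most one $I_3\ni x_3$ contributes for given $I_1$ and $I_2$. Hence \eqref{major} gives
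$$\sum_{I_P}|a_\lambda(I)||I_P|\,D_L^Xf\,D_{L'}^Yg\lesssim c_\lambda\int\Big(\frac{\sigma_L}{\sigma_K}\Big)^{1/2}\mathbf F_{L_S}\Big(\frac{w_{L'}}{w_K}\Big)^{1/2}\mathbf G_{L'_S}\,dx .$$
By Jensen's inequality, $\sum_{L_S\subset3K_S}|L_S|\,\sigma_L\lesssim|K_S|\,\sigma_K$ at every $x$, and similarly for $w$. So by \eqref{count} and the Cauchy--Schwarz inequality, the class contributes at most
$$C2^{-\varepsilon|\nu|}\sum_{K_S}\int\Big(\sum_{L_S\subset3K_S}|L_S|\,\mathbf F_{L_S}^2\Big)^{1/2}\Big(\sum_{L'_S\subset3K_S}|L'_S|\,\mathbf G_{L'_S}^2\Big)^{1/2}dx .$$
Each $L_S$ or $L'_S$ occurs for at most $27$ rectangles $K_S$. The first assertion now follows from \eqref{FG}. If $w=1$, every rectangle is regular, which gives \eqref{unw}.
\end{proof}

\subsubsection{A stopping time in the third variable}

We now change the array in \eqref{three} so that all its entries decay at positive levels. This step does not depend on the weight.

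\begin{prop}\label{rep}
Let $1/2<\theta'<\theta<1$, and let $T$ satisfy \eqref{T1}, \eqref{T2} and $(Z_\theta)$. Then there is an admissible array $\tilde a$ such that $|T(f,g)|\le\Sigma(\tilde a;f,g)$ for $f,g\in\cS_3$, and
\begin{equation}\label{decay}
|\tilde a_\lambda(I)|\lesssim c_\lambda\Big(\frac{|I_1||I_2|}{\av{m_3}|I_3|}\Big)^{\theta'}.
\end{equation}
\end{prop}

\begin{proof}
Fix $\lambda_1$ and $\lambda_2$, and let $S'$ and $P'$ be the parts of $S$ and $P$ in $\{1,2\}$. Put $\varepsilon_0=\min(\alpha,\gamma-\theta)$ and $c=\prod_{i\in S'}\av{m_i}^{-1-\varepsilon_0}$.

Apply \eqref{one} in the first two variables only. The coefficient attached to $R=I_1\times I_2$ is then a form $B_R$ in the third variable. It satisfies \eqref{T1} with constant $Cc$, and its own coefficients $b_{\lambda_3}(J)$ in \eqref{one} are the numbers $a_\lambda(R\times J)$. Moreover, if $FG=0$ then
\begin{equation}\label{tail}
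|B_R(F,G)|\le C_0c\,|R|^\theta\iint\frac{|F(y)||G(x)|}{|x-y|^{1+\theta}}\,dy\,dx .
\end{equation}
To see this, integrate $\cK$ in the first two pairs of variables and use \eqref{Z}. In the $i$th pair, use the size bound if $|m_i|\le1$, and the cancellation of the Haar function if $|m_i|\ge2$. This produces the factor $|I_i|^{1+\theta}\av{m_i}^{\theta-1-\gamma}$. For $i\in P'$, sum it over $m_i$. Division by $|R|$ gives \eqref{tail}.

Write $\kappa_J=c(|R|/|J|)^\theta$. If $\lambda_3=(j,m_3)$ with $m_3\ne0$, then \eqref{tail} gives $|b_{\lambda_3}(J)|\lesssim\av{m_3}^{-1-\theta}\kappa_J$. We also have $|b_{\lambda_3}(J)|\lesssim c\av{m_3}^{-1-\alpha}$. A geometric mean of these bounds gives \eqref{decay}, with $\varepsilon=\min(\varepsilon_0,\alpha(1-\theta'/\theta))$. We leave these coefficients unchanged. For the labels $(1,0),\pi,\pi^*,\mu$ it suffices to arrange the bound $C\min(c,\kappa_J)$. This bound already holds when $|J|\le|R|$.

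\smallskip
\emph{Step 1. The new coefficients.} Define
$$H_RF=\sum_{|J|=|R|}\frac{B_R(F,1_J)}{|J|}\,1_J,\qquad\beta=\beta_R=H_R1 .$$
By \eqref{T1} and \eqref{tail}, $\beta$ is well defined and $|\beta|\lesssim c$. Let $|J|>|R|$. Since $\int_J\int_{J^c}|x-y|^{-1-\theta}\lesssim|J|^{1-\theta}$, the estimate \eqref{tail} gives
\begin{equation}\label{mult}
b_{(1,0)}(J)=\av\beta_J+O(\kappa_J),\qquad b_\pi(J)=d_J\beta,\qquad b_{\pi^*}(J)=d_J\beta+O(\kappa_J).
\end{equation}

Put $r=1/\theta\in(1,2)$. Call $J$ \emph{large} (for $R$) if $|J|>|R|$ and
$$\av{|\beta|^r}_J^{1/r}>8C_0\kappa_J,\qquad\text{that is,}\qquad\int_J|\beta|^r>(8C_0c)^r|R| .$$
The second form of the condition shows that ancestors of large intervals are large. Call $J$ a \emph{stopping interval} if it is not large and its parent is large. The stopping intervals are disjoint and have length at least $|R|$.

For $F,G\in\cS_1$ let $\phi(J)=|J|\av\beta_J\av F_J\av G_J$. Then
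$$\phi(J_-)+\phi(J_+)-\phi(J)=|J|\Big(\av\beta_J\,d_JF\,d_JG+d_J\beta\,\av F_J\,d_JG+d_J\beta\,d_JF\,\av G_J\Big).$$
The sum of the left side over all large $J$ equals the sum of $\phi(J)$ over all stopping intervals. Indeed, the sum telescopes, and $\sum_{|J|=2^j}|\phi(J)|=O(2^{-j})$ as $j\to\infty$. So \eqref{one} remains valid for $B_R$ after the following changes. On large intervals we set
$$\tilde b_{(1,0)}(J)=b_{(1,0)}(J)-\av\beta_J,\qquad\tilde b_\pi(J)=0,\qquad\tilde b_{\pi^*}(J)=b_{\pi^*}(J)-b_\pi(J).$$
On stopping intervals we set $\tilde b_\mu(J)=\av\beta_J$. All other coefficients are unchanged. This defines $\tilde a$, and $|T(f,g)|\le\Sigma(\tilde a;f,g)$.

The new coefficients have the required size. For large $J$ this is \eqref{mult}. If $|J|>|R|$ and $J$ is not large, use \eqref{mult} and $\av{|\beta|}_J\le8C_0\kappa_J$. For stopping intervals of length $|R|$, use $|\beta|\lesssim c$. This proves \eqref{decay}.

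Property (b) holds because the stopping intervals are disjoint. Property (a) is clear for the labels $\pi$ and $\pi^*$. It remains to prove (a) for the two terms $\av\beta_J$.

\smallskip
\emph{Step 2. An $L^2$ estimate.} Fix $I_{S'}$, and let $\chi$ be a function of $(x_{P'},x_3)$ that belongs to $\cS_{|P'|+1}$. Put $F_R=\av\chi_{I_{P'}}$. We claim that
\begin{equation}\label{L2}
\sum_{I_{P'}}|I_{P'}|\,\|H_RF_R\|_2^2\lesssim c^2\|\chi\|_2^2 .
\end{equation}
Take finitely many $G_R\in\cS_1$, each constant on dyadic intervals of length $|R|$. Set $f=h_{I_{S'}}\otimes\chi$ and $g=\sum_{I_{P'}}h_R\otimes G_R$. Let $a'$ be the array that assigns the numbers $c^{-1}a_\lambda(I)$ to the label that is $(1,0)$ on $S'$, $\pi$ on $P'$ and $\lambda_3$ in the third variable, and that vanishes on all other labels. This array is admissible, with constants independent of $\lambda_1$ and $\lambda_2$. Expanding each $B_R$ by \eqref{one} and using \eqref{unw}, we obtain
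$$\Big|\sum_{I_{P'}}|R|\,B_R(F_R,G_R)\Big|\le\Sigma(c\,a';f,g)\lesssim c\,|I_{S'}|\,\|\chi\|_2\Big(\sum_{I_{P'}}|I_{P'}|\,\|G_R\|_2^2\Big)^{1/2}.$$
Since $B_R(F_R,G_R)=\int H_RF_R\cdot G_R$, duality gives \eqref{L2}.

\smallskip
\emph{Step 3. The Carleson conditions.} Suppose that $J$ is large, $F\in\cS_1$, $0\le F\le1$, and $F=1$ on $3J$. By \eqref{tail}, on $J$ we have
$$|\beta-H_RF|\le C_0c|R|^\theta\cdot\frac2\theta|J|^{-\theta}\le4C_0\kappa_J.$$
This is less than half of $\av{|\beta|^r}_J^{1/r}$. Hence
\begin{equation}\label{dom}
\av{|\beta|}_J\le\av{|\beta|^r}_J^{1/r}\le2\inf_JM_r(H_RF).
\end{equation}

Consider first the label $(1,0)$. Fix $I_{S'}$ and $J$, and take finitely many $I_{P'}\subset\Omega$ such that $J$ is large for $R$. Let $\chi$ be the indicator of the union of the sets $I_{P'}\times3J$. Since $r<2$, the estimates \eqref{dom} and \eqref{L2} give
$$\sum|\av{\beta_R}_J|^2|I_{P'}|\lesssim\frac1{|J|}\sum|I_{P'}|\,\|H_RF_R\|_2^2\lesssim c^2|\Omega| .$$

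Now consider the label $\mu$. Fix $I_{S'}$, and take finitely many rectangles $I_{P'}\times J\subset\Omega$ such that $J$ is a stopping interval for $R$. Let $\chi$ be the indicator of the union of the sets $I_{P'}\times3J^{(1)}$. The strong maximal theorem gives $\|\chi\|_2^2\lesssim|\Omega|$. Applying \eqref{dom} to $J^{(1)}$, we get $|\av{\beta_R}_J|\le4\inf_JM_r(H_RF_R)$. For each $R$ the stopping intervals are disjoint, so
$$\sum|\av{\beta_R}_J|^2|I_{P'}||J|\lesssim\sum_{I_{P'}}|I_{P'}|\,\|M_r(H_RF_R)\|_2^2\lesssim c^2|\Omega| .$$
Thus $\tilde a$ is admissible.
\end{proof}

\subsubsection{Estimates on exceptional rectangles}

We can now prove Theorem B with $\theta_0=\max(1/2,1/t)$. Given $\theta>\theta_0$, choose $\theta'\in(\theta_0,\theta)$ and put $\delta=\theta'-1/t$. Then choose $s\in(1,s_0]$ with $s-1/s\le\delta$. Let $\tilde a$ be the array of Proposition \ref{rep}. By Proposition \ref{regular}, we only need to bound the elementary terms in which one of $L,L',K$ is exceptional.

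By Lemma \ref{weights}(a), exceptional rectangles have level at least $1$. Theorem C in Section 4, applied to $w^s$, shows that those of level $n$ satisfy \eqref{embed} with $\Lambda\lesssim n^4$. We claim that, for all $f$ and all $\varphi\ge0$,
\begin{equation}\label{exc}
\sum_{Q\text{ exceptional}}2^{-\delta n(Q)}|Q|\,\av{|f|}_{5Q}\inf_{5Q}\varphi\lesssim\|f\|_{L^2(w)}\|\varphi\|_{L^2(\sigma)} .
\end{equation}
Let $n=n(Q)$. Cut the third side of $5Q$ into $2^n$ equal parts. Each resulting slice $Z$ has negative level, so $\av{\sigma^s}_Z\le A_0\av{\sigma^{-s}}_Z^{-1}\le A_0\av{\sigma^{1/s}}_Z^{s^2}$. Summing over the slices and using $\ell^1\subset\ell^{s^2}$, we find
$$[\sigma]_{5Q}\lesssim2^{n(s-1/s)}\av{\sigma^{1/s}}_{5Q}^s\le2^{\delta n}\av{\sigma^{1/s}}_{5Q}^s .$$
With $q=(2s)'$, H\"older's inequality now gives
$$\av{|f|}_{5Q}\inf_{5Q}\varphi\le\av{|fw^{1/2}|^q}_{5Q}^{1/q}\,[\sigma]_{5Q}^{1/2}\inf_{5Q}\varphi\lesssim2^{\delta n/2}\inf_Q\Big(M_q(fw^{1/2})\,M_{2/s}(\varphi\sigma^{1/2})\Big).$$
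Both $q$ and $2/s$ are less than $2$. So \eqref{exc} follows from \eqref{embed} and the convergence of $\sum n^42^{-\delta n/2}$.

Fix a class, and consider a term that is not regular. Let $N\ge1$ be the largest of the levels of $L$, $L'$ and $K$. The first two sides of these rectangles are at least as long as those of $I$, and their third sides have length at most $2\av{m_3}|I_3|$. So \eqref{decay} gives $|\tilde a_\lambda(I)|\lesssim c_\lambda2^{-\theta'N}$. By \eqref{count}, these terms contribute at most
\begin{equation}\label{bad}
C2^{-\varepsilon|\nu|}\sum_K\ \sum_{L,L'\subset3K}\frac{|L||L'|}{|K|}\,2^{-\theta'N}\av{|f|}_{3L}\av{|g|}_{3L'},
\end{equation}
where the sum is restricted to triples with an exceptional member.

Stretching the first side of $7K$ by the factor $2^{n(K)_+}$ gives a rectangle of negative level. Therefore
$$\sum_{L'\subset3K}\frac{|L'|}{|K|}\av{|g|}_{3L'}\lesssim\av{|g|}_{7K}\lesssim2^{n(K)_+/t}\inf_{7K}M_{-,t}g .$$
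If $L$ is exceptional, we use $2^{-\theta'N}\le2^{-n(K)_+/t}2^{-\delta n(L)}$ and $5L\subset7K$. Each $L$ occurs for at most $27$ rectangles $K$. So this part of \eqref{bad} is at most $C2^{-\varepsilon|\nu|}$ times the left side of \eqref{exc} with $\varphi=M_{-,t}g$.

If $K$ is exceptional, we use $2^{-\theta'N}\le2^{-n(K)/t}2^{-\delta n(K)}$ and $\sum_L|L|\av{|f|}_{3L}\lesssim|K|\av{|f|}_{5K}$, and reach the same bound. If $L'$ is exceptional, we exchange the roles of $(f,w)$ and $(g,\sigma)$.

By Lemma \ref{weights}(b), the sum \eqref{bad} is at most $C2^{-\varepsilon|\nu|}\|f\|_{L^2(w)}\|g\|_{L^2(\sigma)}$. Summing over the classes proves Theorem B, and hence Theorem A. \qed

\section{A packing theorem for Zygmund weights}

\begin{TheoremC}
Let $W$ be a weight with $\av W_Q\av{W^{-1}}_Q\le A_0$ for all rectangles of level at most $0$. For $n\ge1$, let $\mathcal B_n$ be the family of dyadic rectangles $Q$ of level $n$ with
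$$\av W_{5Q}\av{W^{-1}}_{5Q}>250^2A_0 .$$
Then, for every measurable set $\Omega$,
$$\sum_{Q\in\mathcal B_n,\ Q\subset\Omega}|Q|\le C(A_0)\,n^4|\Omega| .$$
\end{TheoremC}

For $Q$ of level $n$ and $i=1,2$, let $Q^{[i]}$ be obtained by replacing $Q_i$ with $Q_i^{(n)}$. This rectangle has level $0$. For $V\in\{W,W^{-1}\}$, let $\mathcal E_i(V)$ be the family of dyadic $Q$ of level $n$ with
$$\av V_Q>2\av V_{Q^{[i]}} .$$
We first count the scales at which $V$ oscillates in one variable, and then combine the two variables.

\subsection{Oscillation in one variable}

\begin{lemma}\label{osc}
Let $\mathcal F\subset\mathcal E_i(V)$ be a finite family in which any two rectangles with the same value of $|Q_i|$ are disjoint. Then $\sum_{Q\in\mathcal F,\,Q\subset\Omega}|Q|\lesssim n^2|\Omega|$ for every $\Omega$.
\end{lemma}

\begin{proof}
Take $i=1$. Let $v$ be an $A_2$ weight on the line, and let $\mathcal J(v)$ be the family of dyadic intervals with $\av v_J>\frac32\av v_{J^{(n)}}$. For such $J$,
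$$\av v_J\lesssim\big(\av v_J^{1/2}-\av v_{J^{(n)}}^{1/2}\big)^2\le n\sum_{l=1}^n\frac{|d_{J^{(l)}}v|^2}{\av v_{J^{(l)}}} .$$
Hence, for every dyadic $J_0$,
\begin{equation}\label{buck}
\sum_{J\in\mathcal J(v),\ J^{(n)}\subset J_0}v(J)\lesssim n^2\sum_{I\subset J_0}|I|\frac{|d_Iv|^2}{\av v_I}\lesssim n^2v(J_0).
\end{equation}
The last step is Buckley's inequality [B]. It also follows from \eqref{haar} with $f=v1_{J_0}$ and $\rho=v$, together with the reverse H\"older inequality.

Consider first those $Q\in\mathcal F$ with $Q\subset\Omega$ and $\av{1_\Omega}_{Q^{[1]}}\le1/2$. Let $E_p$ act in $x_1$. If $|Q_1|=2^{-p}$, the average of $(E_p-E_{p-n})1_\Omega$ over $Q$ is at least $1/2$. By disjointness and orthogonality, the sum of the measures of these rectangles is at most
$$4\sum_p\|(E_p-E_{p-n})1_\Omega\|_2^2\le4n|\Omega| .$$

For the other $Q\subset\Omega$ we have $Q^{[1]}\subset\widetilde\Omega:=\{M1_\Omega>1/2\}$. Put $H=\big(M_Z(V^{-1/2}1_{\widetilde\Omega})\big)^2$. By Jensen's inequality, $H\ge\av V_{Q^{[1]}}^{-1}$ on $Q^{[1]}$. Write $x'=(x_2,x_3)$ and $V_{x'}=V(\cdot,x')$. The lines on which $Q_1\notin\mathcal J(V_{x'})$ contribute at most $\frac32\av V_{Q^{[1]}}$ to $\av V_Q$. The remaining lines therefore contribute at least $\frac12\av V_{Q^{[1]}}$, and so
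$$|Q|\le2\int_{Q_2\times Q_3}1_{\{Q_1\in\mathcal J(V_{x'})\}}\,V_{x'}(Q_1)\,\inf_{Q_1^{(n)}}H(\cdot,x')\,dx' .$$
Given $x'$ and $J$, at most one $Q\in\mathcal F$ has $Q_1=J$ and $x'\in Q_2\times Q_3$. The weights $V_{x'}$ are uniformly in $A_2$ by Lemma \ref{weights}. So \eqref{buck} and the layer cake formula give
$$\sum|Q|\le2\int\sum_{J\in\mathcal J(V_{x'})}V_{x'}(J)\inf_{J^{(n)}}H(\cdot,x')\,dx'\lesssim n^2\int_{\R^3}HV .$$
By Theorem \ref{fef}, $\int HV\lesssim|\widetilde\Omega|\lesssim|\Omega|$.
\end{proof}

\subsection{Proof of Theorem C}

It suffices to consider a finite family $\mathcal B\subset\mathcal B_n$ of rectangles contained in $\Omega$. The set $\Omega^*=\bigcup_{Q\in\mathcal B}5Q$ has measure at most $C|\Omega|$.

Let $Q\in\mathcal B$ and $i\in\{1,2\}$. The rectangle $5Q^{[i]}$ has negative level. Comparing the two $A_2$ products, we find $V\in\{W,W^{-1}\}$ with $\av V_{5Q}>250\av V_{5Q^{[i]}}$. One of the $125$ dyadic translates $Q'$ of $Q$ that make up $5Q$ satisfies $\av V_{Q'}\ge\av V_{5Q}$. Since $(Q')^{[i]}\subset5Q^{[i]}$,
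$$\av V_{(Q')^{[i]}}\le125\av V_{5Q^{[i]}}<\tfrac12\av V_{Q'} .$$
Thus $Q'\in\mathcal E_i(V)$. Also $Q'\subset\Omega^*$ and $Q\subset5Q'$.

Two dyadic rectangles of level $n$ whose $i$th sides have the same length are nested or disjoint, because their other two sides are in a fixed ratio. For each $V$ and each length of the $i$th side, keep the maximal rectangles among the chosen $Q'$. This gives families $\mathcal F_i(V)$ to which Lemma \ref{osc} applies. Set
$$N_i=\sum_V\sum_{Q''\in\mathcal F_i(V)}1_{5Q''} .$$
For $\varphi\ge0$, the estimate \eqref{embed} gives $\int N_i\varphi\lesssim n^2\int_{\Omega^*}M\varphi$. By duality,
$$\|N_i\|_2\lesssim n^2|\Omega|^{1/2},\qquad i=1,2 .$$

Fix a point $x$. Among the rectangles $Q\in\mathcal B$ that contain $x$, the length $|Q_i|$ takes at most $N_i(x)$ values. Such a rectangle is determined by $|Q_1|$ and $|Q_2|$, since its level is $n$. Therefore
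$$\sum_{Q\in\mathcal B}|Q|\le\int N_1N_2\lesssim n^4|\Omega| .$$
This proves Theorem C. \qed

\section{Remarks on the hypotheses}

The operator-valued kernels $\cK_i$ were used only to obtain \eqref{T1} and \eqref{T2}. So Theorem B holds for every bilinear form on $\cS_3\times\cS_3$ that satisfies these two scalar testing conditions and $(Z_\theta)$ with $\theta>\theta_0$. No partial kernel has to be known in advance to be a bounded operator.

As in Journ\'e's theorem, we characterize the boundedness of $T$ together with its partial adjoints, and not that of $T$ alone. The exponent $\alpha$ is arbitrary. To reach the whole class $A_{p,Z}$, however, our proof needs the H\"older exponent $\gamma$ in \eqref{Z} to be arbitrarily close to $1$ in both of the first two variables. We do not know whether this is necessary. The hypotheses of [HLMV] group the variables as $x_1$ and $(x_2,x_3)$, with a separate H\"older exponent for each group, and we do not claim that every paraproduct free operator treated there satisfies \eqref{Z}.

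\begin{thebibliography}{HLMV}

\bibitem[AMV]{AMV} E. Airta, H. Martikainen and E. Vuorinen, Product space singular integrals with mild kernel regularity, J. Geom. Anal. 32 (2022).

\bibitem[BCR]{BCR} G. Beylkin, R. Coifman and V. Rokhlin, Fast wavelet transforms and numerical algorithms I, Comm. Pure Appl. Math. 44 (1991).

\bibitem[B]{B} S. Buckley, Summation conditions on weights, Michigan Math. J. 40 (1993).

\bibitem[CF]{CF} S.-Y. A. Chang and R. Fefferman, A continuous version of duality of $H^1$ with $BMO$ on the bidisc, Ann. of Math. 112 (1980).

\bibitem[CMP]{CMP} D. Cruz-Uribe, J. M. Martell and C. P\'erez, Weights, Extrapolation and the Theory of Rubio de Francia, Birkh\"auser, 2011.

\bibitem[DJ]{DJ} G. David and J.-L. Journ\'e, A boundedness criterion for generalized Calder\'on--Zygmund operators, Ann. of Math. 120 (1984).

\bibitem[F]{F} R. Fefferman, Some weighted norm inequalities for C\'ordoba's maximal function, Amer. J. Math. 106 (1984).

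\bibitem[FP]{FP} R. Fefferman and J. Pipher, Multiparameter operators and sharp weighted inequalities, Amer. J. Math. 119 (1997).

\bibitem[FLM]{FLM} B. Foster, K. Li and H. Martikainen, Flag multiresolutions: $T1$, paraproducts and commutators, arXiv:2609.38092.

\bibitem[FJ]{FJ} M. Frazier and B. Jawerth, A discrete transform and decompositions of distribution spaces, J. Funct. Anal. 93 (1990).

\bibitem[GH]{GH} A. Grau de la Herr\'an and T. Hyt\"onen, Dyadic representation and boundedness of nonhomogeneous Calder\'on--Zygmund operators with mild kernel regularity, Michigan Math. J. 67 (2018).

\bibitem[HLL]{HLL} Y. Han, J. Li and C.-C. Lin, $T1$ theorem on product Carnot--Carath\'eodory spaces, arXiv preprint, 2012.

\bibitem[HLLT]{HLLT} Y. Han, J. Li, C.-C. Lin and C. Tan, Singular integrals associated with Zygmund dilations, J. Geom. Anal. 29 (2019).

\bibitem[HLMV]{HLMV} T. Hyt\"onen, K. Li, H. Martikainen and E. Vuorinen, Multiresolution analysis and Zygmund dilations, arXiv preprint, 2022.

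\bibitem[J]{J} J.-L. Journ\'e, Calder\'on--Zygmund operators on product spaces, Rev. Mat. Iberoamericana 1 (1985).

\bibitem[LN]{LN} A. Lerner and F. Nazarov, Intuitive dyadic calculus: the basics, Expo. Math. 37 (2019).

\bibitem[M]{M} H. Martikainen, Representation of bi-parameter singular integrals by dyadic operators, Adv. Math. 229 (2012).

\bibitem[MPTT]{MPTT} C. Muscalu, J. Pipher, T. Tao and C. Thiele, Bi-parameter paraproducts, Acta Math. 193 (2004).

\bibitem[NRTV]{NRTV} F. Nazarov, A. Reznikov, S. Treil and A. Volberg, A Bellman function proof of the $L^2$ bump conjecture, J. Anal. Math. 121 (2013).

\bibitem[O]{O} Y. Ou, Multi-parameter singular integral operators and representation theorem, Rev. Mat. Iberoam. 33 (2017).

\bibitem[RS]{RS} F. Ricci and E. M. Stein, Multiparameter singular integrals and maximal functions, Ann. Inst. Fourier 42 (1992).

\bibitem[Tr]{Tr} S. Treil, $H^1$ and dyadic $H^1$, in Linear and Complex Analysis, Amer. Math. Soc. Transl. Ser. 2, vol. 226, 2009.

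\bibitem[W]{W} M. Wilson, Weighted Littlewood--Paley Theory and Exponential-Square Integrability, Lecture Notes in Math. 1924, Springer, 2008.

\end{thebibliography}

\end{document}
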